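\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dr}{\delta^{\mathrm r}}
\newcommand{\da}{\delta^{\mathrm a}}

\begin{document}
\title{The Least Voronoi Cell in Eight Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article proves the eight-dimensional counterpart of the Dodecahedral conjecture: every Voronoi cell in a packing of unit balls in $\R^8$ has volume at least $16$, with equality only for the cell of the $E_8$ packing. This strengthens Viazovska's sphere packing theorem, and proves it without modular forms.
\end{abstract}

\section{Introduction}

Let $\Lambda$ be the set of centers of a packing of congruent balls. The Voronoi cell $\Omega(\Lambda,v)$ is the set of points for which $v$ is a nearest center. How small can such a cell be? In the plane the least cell is a regular hexagon, and in three dimensions it is a regular dodecahedron. This article shows that in eight dimensions it is the cell of the lattice $E_8$:
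$$\vol(\Omega(\Lambda,v))\ge\vol(\Omega(E_8,0))=1$$
whenever the points of $\Lambda\subset\R^8$ are at least $\sqrt2$ apart. For balls of unit radius the constant becomes $16$.

\subsection{History}

The three-dimensional statement was conjectured by Fejes T\'oth \cite{FT} and proved by Hales and McLaughlin \cite{HM}. The four-dimensional statement is the $24$-cell conjecture \cite{Mus}. A proof of it is claimed in the preprint \cite{BBMB}, which is not used here.

In eight dimensions, Rogers' bound \cite{Rog} gives $15.80\ldots$ for a cell around a unit ball. Bezdek \cite{Bez} improved this bound without reaching $16$, and his appears to be the best earlier result on individual cells. Remark 2 of his article records an announcement by Hsiang, without details, of a solution to the eight-dimensional packing problem.

\subsection{The sphere packing problem}

Fejes T\'oth studied Voronoi cells in order to bound the density of packings. In three dimensions the least cell does not tile space, and the resulting bound is not sharp. In eight dimensions his approach succeeds.

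Viazovska \cite{Via} proved that $E_8$ is a densest packing by constructing, from modular forms, an optimal function for the Cohn--Elkies bound \cite{CE}. Her theorem bounds the average volume of the cells. It leaves open the possibility that some cells are smaller than the average, as happens in three dimensions. The theorem proved here excludes that possibility, and her theorem is a corollary.

\subsection{Methods}

The plan of the proof comes from Hales's proof of the strong dodecahedral conjecture \cite{Hal}, which builds on work of Marchal \cite{Mar}. The cell is truncated at $\sqrt2$ times the radius of the balls. Its volume is compared with a combination of solid angles and angles about the edges, and a weighted kissing number inequality completes the estimate. The weighted inequality below extends the bound $240$ of Levenshtein \cite{Lev} and Odlyzko and Sloane \cite{OS}, by means of a matrix-valued kernel as in \cite{LOV}.

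Two further ideas are needed in eight dimensions. First, the terms that are normally discarded in the kissing number bound are retained, as a penalty on neighbors that fail to touch. Second, an inequality for nonnegative matrices (Lemma~\ref{excess}) carries that penalty from faces of codimension two to all smaller faces. As a result, no search through the $36$-dimensional space of simplices is required.

\section{Outline}

This section states the theorem and describes its proof.

\subsection{Formulation}

From now on, a \emph{packing} is a subset of $\R^8$ with pairwise distances at least $\sqrt2$. Let $\Omega_{trunc}(\Lambda,v)$ be the intersection of $\Omega(\Lambda,v)$ with the open ball of radius $1$ about $v$. Write $\kappa_n$ for the volume of the unit ball in $\R^n$.

\begin{theorem}\label{main}
For every packing $\Lambda$ and every $v\in\Lambda$,
$$\vol(\Omega_{trunc}(\Lambda,v))\ge1.$$
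Equality holds if and only if the nonzero vectors of $\Lambda-v$ of length less than $2$ form a root system $E_8$, with roots of length $\sqrt2$. In that case $\Omega(\Lambda,v)$ is congruent to $\Omega(E_8,0)$.
\end{theorem}

The truncated cells have disjoint interiors, which gives the following.

\begin{corollary}
The balls of radius $1$ about any $N$ points of a packing cover a volume at least $N$. In particular, no packing of congruent balls in $\R^8$ has density greater than $\kappa_8/16=\pi^4/384$.
\end{corollary}

Three classical facts are used; see \cite{CS}. The lattice $E_8$ has covolume $1$ and covering radius $1$, and its nonzero vectors of length less than $2$ are its $240$ roots. Any $240$ vectors of length $\sqrt2$ in $\R^8$ with integral inner products form such a root system, by the classification of root lattices. Finally, the Gegenbauer polynomials, given by
$$G_0=1,\quad G_1=t,\quad(2l+6)\,tG_l=(l+6)G_{l+1}+lG_{l-1},$$
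yield positive semidefinite matrices $(G_l(x_i\cdot x_j))$ for unit vectors $x_i\in\R^8$.

\subsection{Proof outline}

Each face of the truncated cell has an \emph{excess} $\delta\ge0$, which vanishes when the balls defining the face all touch one another. Section~\ref{sec:geom} develops this notion. The divergence theorem is then applied on every face, to a radial vector field built from the functions of Section~\ref{sec:comp}. The outcome is an identity
$$\vol(\Omega_{trunc})=1+\beta\Big(240-\sum\omega_i\Big)+\text{terms attached to faces},$$
where $\beta>0$ and $\omega_i$ is a weight attached to the $i$th neighbor. Section~\ref{sec:lp} bounds $240-\sum\omega_i$ below by a sum of penalties $P_{ij}\ge0$. Section~\ref{sec:est} shows that every face term is nonnegative, once each face of codimension two has received its penalty.

\section{Computation}\label{sec:comp}

This section constructs some functions of one variable and collects the numerical facts about them. The calculation takes a few hundred arithmetic operations. Throughout the article, $n=8-k$.

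\subsection{Radial functions}

Let $V_n$ be a random variable on $[0,1]$ with density $\frac n2v^{n/2-1}$. Define
$$\Av_{n,\eta}f(y)=\E f\big(\eta-V_n(\eta-y)\big),\qquad L_{n,\eta}f=f-\frac2n(\eta-y)f'.$$
Integration by parts gives $L_{n,\eta}\Av_{n,\eta}f=f$. Set $S_0=(1-y)^{-4}$, $D_0=0$ and $D_1=(1-2y)^{-7/2}$. Define $S_1,\dots,S_7$ and $D_2,\dots,D_7$ by the rule $f_k=\Av_{n,1/(k+1)}f_{k-1}$. Set
$$\gamma_k=1-aS_k+bD_k,\qquad\Psi_k=\gamma_k-\frac2n(1-y)\gamma_k',$$
where the constants $a,b$ are determined by
\begin{equation}\label{ab}
\gamma_7(0)=\gamma_7(1/9)=0.
\end{equation}
The values $0$ and $1/9$ are those taken by $1-|x|^2$ at the vertices of $\Omega(E_8,0)$.

\subsection{Power series}

Write $f[j]$ for the coefficient of $y^j$ in $f$. The relation $L_{n,1/(k+1)}f_k=f_{k-1}$ reads
\begin{equation}\label{rec}
(n+2j)f_k[j]=nf_{k-1}[j]+\frac{2j+2}{k+1}f_k[j+1].
\end{equation}
The functions $S_k,D_k$ are averages of $S_0(c+wy)$, $D_1(c+wy)$, with $0\le w\le1$ and $0\le c\le(1-w)/2$. Their series therefore converge for $|y|<1/2$, and
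\begin{equation}\label{ratio}
0\le(j+1)f_k[j+1]\le(2j+7)f_k[j].
\end{equation}
Direct integration gives $S_1[0]=35\pi/4-77/3$ and
$$D_2(y)=\frac{54\sqrt3}{5}\,\frac{8r^2+9r+3}{r^5(r+1)^3},\qquad r=\sqrt{3-6y}.$$
Thus (\ref{rec}), run upward, gives the coefficients of $S_1$ and $D_2$ exactly. For each later function, (\ref{rec}) and (\ref{ratio}) enclose $f_k[20]$ in an interval, and (\ref{rec}), run downward, encloses the lower coefficients. Tails are bounded by geometric series, using (\ref{ratio}).

The results follow. Each decimal in this subsection is correct to within one unit in its last place. First,
\begin{align*}
S_7(0)&=4.05040,&9(S_7(1/9)-S_7(0))&=0.52397,&a&=0.40175,\\
D_7(0)&=8.81199,&9(D_7(1/9)-D_7(0))&=2.95732,&b&=0.07118.
\end{align*}
Next, $S_1[4]=30.99$, $9\gamma_7'(0)=-0.0866$, $9\gamma_7'(1/9)=0.1014$, and
$$\begin{array}{c|cccccc}
k&\gamma_k(0)&\Psi_k[0]&\Psi_k[1]&\Psi_k[2]&\Psi_k[3]&\Psi_k(\frac1{k+1})\\\hline
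2&0.1791&0.65904&-1.6031&-6.034&-20.780&-7.89\\
3&0.0859&0.45872&-1.8446&-5.543&-16.196&-1.099\\
4&0.0358&0.28647&-1.6516&-3.823&-9.320&-0.3403\\
5&0.0118&0.15559&-1.2111&-2.054&-4.098&-0.1326\\
6&0.0024&0.06816&-0.7208&-0.833&-1.327&-0.0570\\
7&0&0.01924&-0.3241&-0.226&-0.280&-0.0255
\end{array}$$
The last column is computed from $\Psi_k=\gamma_{k-1}-\frac{2(1-y)}{n+2}\gamma_{k-1}'$, which holds at $y=1/(k+1)$. Finally, $\Psi_3[4]=-45.55$ and
\begin{equation}\label{psi2}
\Psi_2(\tfrac2{15})=0.254,\quad\Psi_2(\tfrac16)=0.029,\quad\Psi_2(\tfrac15)=-0.319,\quad\Psi_2(\tfrac14)=-1.308.
\end{equation}

\subsection{Polynomial bounds}

\begin{lemma}\label{signs}
If $2\le k\le7$ and $j\ge4$, then $\gamma_k[j]>0$ and $\Psi_k[j]<0$. In particular, $\Psi_k$ is concave and decreasing on $[0,1/2)$.
\end{lemma}

\begin{proof}
Since $n\Psi_k[j]=(n+2j)\gamma_k[j]-(2j+2)\gamma_k[j+1]$, it is enough to prove
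$$(2j+2)\gamma_k[j+1]\ge\frac{17-k}8(n+2j)\gamma_k[j]>0\qquad(j\ge4).$$
For $k=1$ this follows from $\gamma_1[4]>0$ and (\ref{ratio}), whose second inequality is an equality for $D_1$. For $k\ge2$, iteration of (\ref{rec}) gives
$$\gamma_k[j]=\sum_{l\ge0}w_{j,l}\gamma_{k-1}[j+l],\qquad
w_{j,l}=\frac{n}{(k+1)^l}\,\frac{\prod_{m=1}^l(2j+2m)}{\prod_{m=0}^l(n+2j+2m)}.$$
With $i=j+l$, one has $(2j+2)w_{j+1,l}=(n+2j)w_{j,l}\frac{2i+2}{n+2i+2}$. The claim follows by induction on $k$, since $\frac{n+2i+1}{n+2i+2}\ge\frac{17-k}{18-k}$.
\end{proof}

\begin{lemma}\label{minor}
The following bounds hold for $0\le y\le1/(k+1)$, except that the first is asserted for $0\le y\le1/5$:
\begin{align*}
\Psi_2&\ge0.659-1.604y-16.5y^2,&\Psi_3&\ge0.458-1.845y-17.6y^2,\\
\Psi_4&\ge0.286-1.652y-7.43y^2,&\Psi_5&\ge0.155-1.212y-3.12y^2,\\
\Psi_6&\ge0.068-0.721y-1.1y^2,&\Psi_7&\ge0.0192-0.325y-0.28y^2,
\end{align*}
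$$\Psi_3\ge0.4586-1.845y-5.55y^2-16.2y^3-45.6y^4-328y^5.$$
\end{lemma}

\begin{proof}
Let $p$ be the polynomial on the right and $d$ its degree. The coefficients of $\Psi_k-p$ are nonnegative below degree $d$ and negative above it. Hence $(\Psi_k-p)/y^d$ is decreasing. The values above show that it is positive at the right endpoint.
\end{proof}

\section{Geometry of Voronoi Cells}\label{sec:geom}

This section describes the faces of the truncated cell. Assume $0\in\Lambda$, and write $y=1-|x|^2$ for $x\in\R^8$.

\subsection{Faces}

Let $v_i$ run over the finitely many points of $\Lambda$ with $0<|v_i|<2$, and set $w_i=2v_i/|v_i|^2$. Then
$$\Omega_{trunc}=\Omega_{trunc}(\Lambda,0)=\{x:|x|<1,\ x\cdot w_i\le1\text{ for all }i\}.$$
Define a symmetric matrix $A$ by
$$A_{ii}=\alpha_i=2-|w_i|^2\in[0,1),\qquad A_{ij}=1-w_i\cdot w_j\quad(i\ne j).$$
Since $|w_i-w_j|=|v_i-v_j|\,|w_i|\,|w_j|/2$, the packing condition becomes
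\begin{equation}\label{pack}
A_{ij}\ge\alpha_i\alpha_j/4\ge0.
\end{equation}
The matrix $M=I-A$ has entries $w_i\cdot w_j-1$. For a set $\sigma$ of $k$ indices, let $M_\sigma$ be the principal submatrix, and let
$$F_\sigma=\{x\in\Omega_{trunc}:x\cdot w_i=1\text{ for }i\in\sigma\}.$$
Call $\sigma$ a \emph{simplex} if $M_\sigma$ is positive definite; the empty set is included. In that case $M_\sigma^{-1}=\sum_{m\ge0}A_\sigma^m$ has nonnegative entries, by the Perron--Frobenius theorem. Set
$$z=M_\sigma^{-1}\mathbf1,\qquad u=1+\sum_{i\in\sigma}z_i,\qquad\eta=\frac1u,\qquad o=\frac1u\sum_{i\in\sigma}z_iw_i.$$
Note that $z_i\ge1$. Let $\Delta$ be the Gram determinant of the $w_i$, $i\in\sigma$. These symbols carry the index $\sigma$ when necessary.

The next lemma is a matrix form of \cite[Lemma 2]{Bez}. It also belongs to the theory of acute-angled hyperbolic polyhedra \cite{Vin}, in the Klein model.

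\begin{lemma}\label{faces}
The set $F_\sigma$ is nonempty exactly when $\sigma$ is a simplex. It then has dimension $n=8-k$, it contains $o$ in its relative interior, and $|x-o|^2=\eta-y$ on $F_\sigma$.
\end{lemma}

\begin{proof}
Let $x\in F_\sigma$, and let $\lambda\ne0$ have nonnegative entries. Then $\sum\lambda_i=x\cdot\sum\lambda_iw_i<|\sum\lambda_iw_i|$, so that $\lambda^TM_\sigma\lambda>0$. By (\ref{pack}), changing signs in $\lambda$ does not decrease this quadratic form. Thus $\sigma$ is a simplex.

Conversely, if $M_\sigma$ is positive definite, then so is the Gram matrix, and the $w_i$ are independent. One has $o\cdot w_j=1$ for $j\in\sigma$, and $o\cdot w_j\le1-\eta$ for $j\notin\sigma$. Hence $|o|^2=1-\eta$, and $o$ is the foot of the perpendicular from $0$ to the face.
\end{proof}

\subsection{Excess}

The \emph{excess} of a simplex is $\delta=u-k-1\ge0$. Since $z=\mathbf1+A_\sigma z$, it is the sum of a radial and an angular part:
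$$\dr=\sum_{j}\alpha_jz_j,\qquad\da=\sum_{j\ne l}A_{jl}z_l.$$
Write $\sigma-i$ for $\sigma\setminus\{i\}$. The following lemma shows that excess is always visible in the subsimplices.

\begin{lemma}\label{excess}
If $k\ge2$, then $u_{\sigma-i}\le u-1$ and $\delta_{\sigma-i}\le\delta$ for $i\in\sigma$. Moreover,
$$\sum_{i\in\sigma}z_i\,\dr_{\sigma-i}\ge(k-1)\dr,\qquad\sum_{i\in\sigma}z_i\,\da_{\sigma-i}\ge(k-2)\da.$$
\end{lemma}

\begin{proof}
Let $j\ne i$ lie in $\sigma$. Positive definiteness gives $A_{ij}<1$. From $z_i\ge1+A_{ij}z_j$ and $z_j\ge1+A_{ij}z_i$ it follows that $z_i\ge1/(1-A_{ij})$, that is, $1+A_{ij}z_i\le z_i$. The vector $M_{\sigma-i}(z_l)_{l\ne i}$ has entries $1+A_{ij}z_i\in[1,z_i]$. Applying the nonnegative matrix $M_{\sigma-i}^{-1}$ gives
$$z_l^{\sigma-i}\le z_l\le z_i\,z_l^{\sigma-i}.$$
The left inequality gives $u_{\sigma-i}\le u-z_i\le u-1$. Multiply the right inequality by $A_{jl}$ and sum over $i\notin\{j,l\}$. There are $k-1$ such indices if $j=l$, and $k-2$ otherwise. Summation over $j,l$ completes the proof.
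\end{proof}

\subsection{Flux}

For a function $f$ of $y$, set
$$\langle f\rangle_\sigma=\frac{n!}{8!}\sqrt{\Delta}\int_{F_\sigma}f,$$
where the integral is evaluation when $n=0$. Write $L_\sigma=L_{n,\eta}$.

\begin{lemma}\label{flux}
Let $k\le7$. For every smooth $f$,
\begin{equation}\label{div}
\langle L_\sigma f\rangle_\sigma=\sum_{\rho}\frac{z_j^\rho}{u_\rho}\langle f\rangle_\rho+\phi_\sigma f(0),
\end{equation}
where $\rho=\sigma\cup\{j\}$ runs over the simplices with one more element. The number $\phi_\sigma$ is a positive multiple of the $(n-1)$-dimensional measure of the part of $\partial F_\sigma$ on the unit sphere. For $f=(\eta-y)^{-n/2}$, the identity holds with left side $n!\sqrt\Delta\,\kappa_n/8!$.
\end{lemma}

\begin{proof}
The field $(x-o)f/n$ on $F_\sigma$ has divergence $L_\sigma f$. The flat pieces of the boundary are the sets $F_\rho$, and by Lemma~\ref{faces} they overlap only in lower dimension. The point $o_\sigma$ is the orthogonal projection of $o_\rho$ to the span of the $w_i$, $i\in\sigma$. Thus the normal component of $x-o$ on $F_\rho$ is
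$$|o_\rho-o_\sigma|=\frac{z_j^\rho}{u_\rho}\sqrt{\Delta_\rho/\Delta_\sigma}.$$
Apply the divergence theorem. The singular field $(x-o)/(n|x-o|^n)$ has total flux $\kappa_n$.
\end{proof}

\subsection{Second moments}

Set $(\nu_2,\dots,\nu_8)=(1.38,\,1.25,\,1.07,\,0.84,\,0.58,\,0.3,\,0)$.

\begin{lemma}\label{moment}
If $k\ge2$, the mean of $y^2$ on $F_\sigma$ is at most $(u+\nu_k)^{-2}$. If $k=2$, the mean of $L_\sigma(y^2)$ is at most $(u+2.25)^{-2}$.
\end{lemma}

\begin{proof}
Use downward induction from the trivial case $k=8$. Give each piece of $\partial F_\sigma$ a probability proportional to the volume of the cone over it with apex $o$, and let $y'$ be the value of $y$ at a random boundary point. With $\nu=1+\nu_{k+1}$, induction and Lemma~\ref{excess} give $\E y'^2\le(u+\nu)^{-2}$. By the divergence theorem, $\E y'^2$ is the mean of $L_\sigma(y^2)$, which gives the second statement.

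At a uniform point of $F_\sigma$, the function $y$ is distributed as $(1-V_n)\eta+V_ny'$, with $V_n$ independent of $y'$. Therefore
$$\E y^2\le\eta^2\,\E(1-rV_n)^2,\qquad r=\nu/(u+\nu).$$
It remains to show that $h(r)=1-(\E(1-rV_n)^2)^{1/2}$ is at least $\nu_k/(u+\nu_k)$. As $h$ is concave and $h(0)=0$, the ratio $h(r)/r$ increases with $u$, while $\nu_k/(r(u+\nu_k))$ decreases. So it suffices to check, at $u=k+1$, that
$$1-\frac{2nr}{n+2}+\frac{nr^2}{n+4}\le\Big(\frac u{u+\nu_k}\Big)^2.$$
For $k=2,\dots,7$, the two sides are separated by $0.468$, $0.58$, $0.678$, $0.769$, $0.852$, $0.9287$, respectively.
\end{proof}

\section{Linear Programming Bounds}\label{sec:lp}

This section proves a weighted kissing number inequality with a remainder term.

\subsection{Weights}

The simplex $\{i\}$ has excess $\delta_i=\alpha_i/(1-\alpha_i)$, and $u_i=2+\delta_i$. Set
$$\xi_i=\frac12-\eta_i=\frac{\delta_i}{2u_i},\qquad e_i=\frac{\sqrt2}{|w_i|}=\sqrt{1+2\xi_i},\qquad\theta_i=\frac{e_i-1}{0.31}.$$
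Call $i$ \emph{near} if $\alpha_i\le3/4$. Then $\xi_i\le0.3$ and $\theta_i\le0.8546$. For near $i$, put $Q_i=\theta_i/(1-\theta_i)$ and
$$\omega_i=\frac1{1+2.7Q_i+4.6Q_i^2}=\frac{(1-\theta_i)^2}{1+0.7\theta_i+2.9\theta_i^2}.$$
For all other $i$, put $\omega_i=0$.

\begin{lemma}\label{weights}
A near index satisfies $e\omega\ge(1-2.8\xi)^{7/2}$ and $e^6\omega\ge(1-\theta)^2$.
\end{lemma}

\begin{proof}
Since $\xi=0.31\theta+0.04805\theta^2$, one has $0<1-2.8\xi\le(1-\theta)(1+0.132\theta)$. The first claim then follows from
\begin{gather*}
(1+0.132\theta)^{7/2}\le1+0.462\theta+0.092\theta^2\le e(1+0.2\theta),\\
(1+0.2\theta)(1+0.7\theta+2.9\theta^2)\le1+\tfrac32\theta+\tfrac{15}8\theta^2+\tfrac{35}{16}\theta^3\le(1-\theta)^{-3/2}.
\end{gather*}
The second follows from $e^6\ge1+1.86\theta+1.44\theta^2+0.59\theta^3\ge1+0.7\theta+2.9\theta^2$.
\end{proof}

\subsection{The kernel}

Define polynomials
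\begin{gather*}
\pi_0=t(t+\tfrac12)(t+1),\qquad\pi_1=t^3+0.9t^2+0.06t-0.035,\\
\pi_2=7t^3+2.9t^2-0.97t-0.179,\qquad K_0=\tfrac{160}3(t-\tfrac12)\pi_0^2,\\
K_1=\tfrac{160}3(t-0.655)(\pi_1/0.46)^2,\qquad K_2=24(t+1)(t-0.7)\pi_2^2.
\end{gather*}
Their coefficients $K_{m,l}$ in the basis $G_0,\dots,G_8$, rounded, are
{\small$$\begin{array}{c|ccccccccc}
K_0&1&7&22.5&45.5&62.13&58.33&34.38&9.17&0\\
K_1&0.0021&2.54&12.31&36.45&66.47&86.74&74.40&43.32&0\\
K_2&0.0023&6.31&22.93&79.23&141.46&237.72&255.61&228.11&131.38
\end{array}$$}
In each column $K_{1,l}^2\le K_{0,l}K_{2,l}$. Also, $K_{0,0}=1$ and $K_0(1)=240$ exactly, while $2K_1(1)\le240\cdot2.7$ and $K_2(1)\le240\cdot4.6$.

For near $i,j$, let $t$ be the cosine of the angle between $w_i$ and $w_j$, and set
$$K(i,j)=\omega_i\omega_j\big(K_0(t)+(Q_i+Q_j)K_1(t)+Q_iQ_jK_2(t)\big).$$
Set $K(i,j)=0$ if either index is not near. The \emph{penalty} of a pair $i\ne j$ is $P_{ij}=-K(i,j)/120$.

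\begin{theorem}\label{kiss}
The penalties are nonnegative, and
\begin{equation}\label{L240}
\sum_i\omega_i+\sum_{i<j}P_{ij}\le240.
\end{equation}
If $\{i,j\}$ is a simplex with $\delta_i+\delta_j\le2$, then
\begin{equation}\label{pen}
P_{ij}\ge0.96^2\sqrt\Delta\,\frac{\da}{(u-1)^5}.
\end{equation}
\end{theorem}

The rest of this section proves the theorem. By the table, each $G_l$ makes a nonnegative contribution to $\sum_{i,j}K(i,j)$, and $G_0$ contributes at least $(\sum\omega_i)^2$. Moreover, $K(i,i)\le240\omega_i$. Thus
$$240\sum_{i<j}P_{ij}\le\Big(\sum\omega_i\Big)\Big(240-\sum\omega_i\Big)\le240\Big(240-\sum\omega_i\Big),$$
which is (\ref{L240}).

Now fix two near indices, say $1$ and $2$. Put
$$N_0=(1-\theta_1)(1-\theta_2),\qquad N_2=\theta_1\theta_2,\qquad N_1=1-N_0-N_2.$$
Then $N_1^2\ge4N_0N_2$ and $N_0K(1,2)=\omega_1\omega_2\sum N_mK_m(t)$. Also,
$$t=(1-A_{12})\bar t,\qquad\text{where }\bar t=\frac{e_1e_2}2=\frac12+0.155(N_1+2.31N_2).$$
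The next two subsections show that $K(1,2)\le0$, and that
\begin{equation}\label{Kbound}
-K(1,2)\ge480\,\omega_1\omega_2(\bar t-t)\,t^4\sqrt{1-t^2}
\end{equation}
if $t>0$ and $\delta_1+\delta_2\le2$.

\subsection{Small angles}

Suppose $t\ge1/2$, and write $\tau=t-1/2=0.155\zeta$. By (\ref{pack}),
$$t\le\frac{e_1^2+e_2^2-1}{2e_1e_2}=\frac{e_1+e_2-1}2-(e_1-1)(e_2-1)\frac{1+e_1+e_2}{2e_1e_2}.$$
As $e_i^2\le1.6$, this gives
$$\zeta\le\zeta^*=\theta_1+\theta_2-0.68\,\theta_1\theta_2=N_1+1.32N_2.$$
In particular, $\tau\le0.188$. The functions $\varphi_m=\pi_m/\pi_0$ are
$$\varphi_1=1-\frac{0.07}t-\frac{0.14}{t+\frac12}-\frac{0.39}{t+1},\qquad
\varphi_2=7-\frac{0.358}t-\frac{0.624}{t+\frac12}-\frac{6.618}{t+1}.$$
Put $g=\frac{160}3\pi_0^2$. Since $\varphi_1\ge\varphi_1(1/2)=0.46$, the Cauchy--Schwarz inequality gives $\varphi_1'^2\le\frac12(1-\varphi_1)|\varphi_1''|\le\varphi_1|\varphi_1''|$. So $(\varphi_1/0.46)^2$ is concave. Its secant through $\zeta=0,1$ is $1+r\zeta$, with $0.35<r<0.37$. On both sides of $\zeta=1$ it follows that
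$$-K_1/g\ge0.155(1-\zeta)(1+r\zeta).$$
Concavity also gives $\varphi_2\ge1.248+4.1\tau$ for $\tau\le0.2$, and so
$$-K_2/g\ge(0.2-\tau)(1.05+7.6\tau)\ge0.155(1.32-\zeta)(1+0.6\zeta).$$
In the last step the difference is concave, and is positive at $\tau=0$ and $\tau=0.188$. Together these bounds give
$$-\sum N_mK_m/g\ge N_0(\bar t-t)+0.155F(\zeta),$$
where
$$F(\zeta)=N_1(1-\zeta)(1+r\zeta)+N_2(1.32-\zeta)(1+0.6\zeta)-N_0(N_1+2.31N_2).$$
The function $F$ is concave, and $F(0)\ge N_1^2-2.31N_0N_2\ge0$. Using $\zeta^*\ge N_1+N_2$ and $N_1^2\ge4N_0N_2$,
\begin{align*}
F(\zeta^*)&=r\zeta^*N_0N_1+0.32(0.6-r)\zeta^*N_1N_2+(0.792\zeta^*-0.99)N_0N_2\\
&\ge N_0N_2(1.4N_0+1.14N_1+1.07N_2-0.99)\ge0.
\end{align*}
Hence $-K(1,2)\ge\omega_1\omega_2(\bar t-t)g\ge0$. Since $\pi_0\ge(\frac32+\sqrt2)t^2$ and $1-t^2\le3/4$, inequality (\ref{Kbound}) follows.

\subsection{Large angles}

For $t\le1/2$, each $K_m$ is nonpositive, so $K(1,2)\le0$. Suppose further that $t>0$ and $\delta_1+\delta_2\le2$. Then $\xi_1+\xi_2\le1/3$ by concavity, and $\bar t\le2/3$. With $N_1^2\ge4N_0N_2$, this gives
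$$N_0(\bar t-\tfrac12)\le\min(N_0/6,\ 0.155N_1).$$
Write $-K_0=480t^4(\frac12-t+X)$ and $-K_1=480t^4Y$, where
$$X=(\tfrac12-t)\Big(\frac{\pi_0^2}{9t^4}-1\Big),\qquad Y=(0.655-t)\Big(\frac{\pi_1}{1.38t^2}\Big)^2.$$
Both are nonnegative, and (\ref{Kbound}) follows once $6X+Y/0.155\ge1$. The function $6X$ is decreasing. It exceeds $1$ at $t=0.2$ and $0.73$ at $t=0.26$. On $[0.2,0.5]$, the function $\pi_1/t^2$ is positive and concave, so $Y$ is log-concave. The values of $Y/0.155$ at $t=0.2,\,0.26,\,0.5$ are at least $0.42,\,1,\,1$. This covers all $t\in(0,1/2]$.

\subsection{The penalty of a simplex}

Let $\{1,2\}$ be a simplex with $\delta_1+\delta_2\le2$. Both indices are near, and $t>0$ since $A_{12}<1$. As $\sqrt\Delta=\sqrt{1-t^2}/\bar t$, inequality (\ref{Kbound}) and Lemma~\ref{weights} give
$$P_{12}/\sqrt\Delta\ge N_0^2A_{12}(1-A_{12})^4/16.$$
Put $m_i=1+\delta_i=1/(1-\alpha_i)$, with $m_1\ge m_2$. Then $\da=(u-1)A_{12}$ and
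$$u-1=\frac{m_1+m_2+2A_{12}m_1m_2}{1-A_{12}^2m_1m_2}\ge\frac{m_1+m_2}{1-A_{12}}.$$
So (\ref{pen}) follows from $N_0\ge0.96\cdot4/(m_1+m_2)^2$.

To prove this, note that $\theta$ is a convex function of $\alpha$, with values at most $0$, $0.5$, $0.725$ at $\alpha=0,\frac12,\frac23$. Hence $1-\theta_i\ge1/m_i$ when $m_i\le2$, which settles the case $m_1\le2$. If $2<m_1\le3$, then $m_2\le4-m_1$, and
$$1-\theta_1\ge\frac{1.35}{m_1}-0.175\ge0.24(4-m_1)\ge0.96\,\frac{4m_2}{(m_1+m_2)^2}.$$
Multiplication by $1-\theta_2\ge1/m_2$ completes the proof of Theorem~\ref{kiss}.\qed

\section{The Main Estimate}\label{sec:est}

This section writes the volume as a sum over faces and estimates each term.

\subsection{Strategy: a volume identity}

Attach to each simplex with $k\le7$ a function
$$\Gamma_\sigma=(\gamma_k+s_\sigma)/(k+1).$$
The term $s_\sigma$ is a surplus that the face passes to its boundary. Take $s_\emptyset=0$, and define $s_i$ by
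$$\Gamma_i=(1-\eta_i)\Av_{7,\eta_i}\gamma_0+\tfrac12b\,e_i\omega_i(2\eta_i-2y)^{-7/2}.$$
Note that $s_i=0$ when $\alpha_i=0$. For larger simplices, set
$$s_\sigma=\begin{cases}
\big(\da(21y^2+\frac18)+10.5\,\dr y^2\big)/u,&k=2,\\
c_3(\da+\frac23\dr)/(\delta+d_3),&k=3,\\
c_k\delta/(\delta+d_k),&4\le k\le7,
\end{cases}$$
with the constants
$$\begin{array}{c|ccccc}
k&3&4&5&6&7\\\hline
c_k&0.085&0.0306&0.0122&0.00535&0.00162\\
d_k&2&3&4&6&8
\end{array}$$
In every case $\Gamma_\sigma(0)\ge0$. For $k=1$ the inequality is strict, because $\Av_{7,\eta_i}\gamma_0(0)\ge1-aS_1(0)>0$.

For $k\ge2$, define
$$R_\sigma=\sum_{i\in\sigma}\frac{z_i}u\Gamma_{\sigma-i}-L_\sigma\Gamma_\sigma,$$
omitting the last term when $k=8$. Apply (\ref{div}) to each $\Gamma_\sigma$. The left side is $\vol(\Omega_{trunc})-a\kappa_8$ for $\sigma=\emptyset$. It is $(1-\eta_i)\langle\gamma_0\rangle_i+\beta\omega_i$ for $\sigma=\{i\}$, where
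$$\beta=b\kappa_7/128=b\kappa_6/140.$$
Adding all of these identities gives
\begin{equation}\label{ident}
\vol(\Omega_{trunc})=a\kappa_8-\beta\sum_i\omega_i+\sum_{|\sigma|\ge2}\langle R_\sigma\rangle_\sigma+\sum_{|\sigma|\le7}\phi_\sigma\Gamma_\sigma(0).
\end{equation}
For $2\le k\le7$, the relation $\gamma_{k-1}=L_{n,1/(k+1)}\gamma_k$ yields
\begin{equation}\label{Theta}
\Theta:=k(k+1)uR_\sigma=\delta\Psi_k+(k+1)\sum_{i\in\sigma}z_is_{\sigma-i}-kuL_\sigma s_\sigma.
\end{equation}

Consider $\Lambda=E_8$. The matrix $A$ is integral, so $A_\sigma=0$ for each simplex. Thus $R_\sigma$ vanishes on $F_\sigma$, by (\ref{Theta}), or by $\gamma_7(1/9)=0$ when $k=8$. The cell is a polytope in the closed unit ball, so $\phi_\sigma=0$ for $k\le6$. For $k=7$, one has $\Gamma_\sigma(0)=0$ by (\ref{ab}). Hence (\ref{ident}) gives the exact relation
\begin{equation}\label{const}
a\kappa_8-240\beta=1.
\end{equation}
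This also checks the calculation of Section~\ref{sec:comp}, where the two terms come to $1.6306$ and $0.6306$.

\begin{theorem}\label{est}
If $k\ge3$, then $\langle R_\sigma\rangle_\sigma\ge0$. If $\sigma=\{i,j\}$, then
$$\langle R_\sigma\rangle_\sigma+\beta P_{ij}\ge0,$$
with strict inequality when $\delta>0$.
\end{theorem}

The proof occupies the next six subsections. Lemma~\ref{excess} is used throughout.

\subsection{Vertices}

Let $k=8$. Write $\gamma_7=-y(\frac19-y)q(y)$, so that
$$q(y)=\sum_{j\ge2}\gamma_7[j]\,\frac{y^{j-1}-9^{1-j}}{y-1/9}.$$
By Lemma~\ref{signs}, $q$ is convex on $[0,1/9]$. Its endpoint values are $-9\gamma_7'(0)$ and $9\gamma_7'(1/9)$. Hence $q\le0.087(1+2y)$ and $(1-y)^2q\le0.087<54c_7$. At the point $F_\sigma$, where $y=\eta$,
$$8uR_\sigma\ge(u-1)\gamma_7(\eta)+\frac{6c_7\delta}{u-1}=\frac{\delta\,\big(54c_7-(1-\eta)^2q(\eta)\big)}{9(u-1)}\ge0.$$

\subsection{Codimensions four to seven}

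Let $p_k$ be the quadratic lower bound for $\Psi_k$ in Lemma~\ref{minor}. Its nonconstant coefficients are negative. By Lemma~\ref{moment}, the mean of $\Theta$ is therefore at least $\delta$ times
$$p_k\Big(\frac1{u+\nu_k}\Big)+\frac{(k+1)(k-2)c_{k-1}}{\delta+d_{k-1}}-\frac{kc_ku}{\delta+d_k},\qquad u=\delta+k+1.$$
Multiply by $(u+\nu_k)^2(\delta+d_{k-1})(\delta+d_k)$, omitting the last factor when $k=7$. The result is a polynomial in $\delta$ whose coefficients are at least those of
$$\begin{array}{llll}
7.3-7.9\delta+1.75\delta^3&(k=4),\quad&1.8-3.1\delta+2.3\delta^2&(k=5),\\
2.3-2.4\delta+1.2\delta^2&(k=6),&0.12-0.06\delta+0.06\delta^2&(k=7).
\end{array}$$
Each of these is positive for $\delta\ge0$.

\subsection{Codimension three}

In this case $\Theta$ is nonnegative at every point. By (\ref{Theta}),
$$\Theta\ge\da\Big(\Psi_3+\frac{84y^2+0.5}{u-1}-\frac{0.255u}{u-2}\Big)+\dr\Big(\Psi_3+\frac{84y^2}{u-1}-\frac{0.17u}{u-2}\Big).$$
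Here $4\le u\le1/y$. Since $u(u-1)/(u-2)\ge6$, the second bracket is at least the first. The first, multiplied by $u-1$, is concave in $u$, so only the endpoints need be checked.

At $u=4$, three times the bracket is at least $0.344-5.535y+31.2y^2>0$. At $u=1/y$, the quintic bound of Lemma~\ref{minor} and $y\le1/4$ show that the bracket is at least
$$f(y)=(0.2036-1.855y-6.07y^2+66.26y^3)+(34.82y^4-260y^5).$$
The cubic exceeds $0.005$ for $y\ge0$, and the remaining part exceeds $-0.003$ for $y\le0.15$. On $[0.15,0.25]$, the function $f'/y^2$ is concave and is positive at both ends, so $f$ increases. Thus $f>0$.

\subsection{The surplus of a facet}

Put $Z=1/(1-2y)$, and
$$H(y)=bZ^{7/2}(7Z-9.8)=19.6\,bZ^{9/2}(y-\tfrac17).$$
Write $H_+=\max(H,0)$.

\begin{lemma}\label{facet}
Let $0\le y\le1/3$ and $y<\eta_i$. If $i$ is near, then
$$s_i\ge1.12\min(\xi_i,\tfrac14)+\delta_iH_+/4.$$
If $i$ is not near and $y\le1/6$, then $s_i\ge0.177$.
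\end{lemma}

\begin{proof}
Drop the index. Let $\rho=1-y$ and $\Phi(r)=r\,\E(r+V_7(\rho-r))^{-4}$. By definition,
$$s=\Big[2\xi-2a\big(\Phi(\tfrac12+\xi)-\Phi(\tfrac12)\big)\Big]+bZ^{7/2}\Big[\frac{e\omega}{(1-2\xi Z)^{7/2}}-1\Big].$$
The binomial series gives $\Phi(r)=r\rho^{-4}\sum_{j\ge0}h_j(1-r/\rho)^j$, where $h_0=1$ and $h_j=\frac{2j+6}{2j+7}h_{j-1}$. Therefore
$$\Phi'(r)=\rho^{-4}\sum_{j\ge1}\frac{jh_{j-1}}{2j+7}(1-r/\rho)^{j-1}.$$
The first coefficient is $1/9$. The largest ones occur at $j=6,7$ and are less than $0.21$. So $\Phi'(r)\le\rho^{-4}(\frac19+0.21(2\rho-1))$ for $\frac12\le r\le\rho$, and this bound decreases with $\rho$. The first term of $s$ is thus at least
$$1.61\xi\ \ (y\le\tfrac17),\qquad1.58\xi\ \ (y\le\tfrac16),\qquad1.26\xi\ \ (y\le\tfrac13).$$
If $i$ is not near, this gives $s\ge1.58\cdot0.3-1.5^{7/2}b>0.177$.

If $i$ is near, Lemma~\ref{weights} and Bernoulli's inequality bound the second term below by $\xi H/(1-2\xi Z)$. For $y\ge1/7$, this is at least $\xi H/(1-2\xi)=\delta H/4$, as required. For $y\le1/7$, one has $H\le0$, and the bound
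$$s\ge1.61\xi+\xi H/(1-2\xi Z)$$
is concave in $\xi\in[0,0.3]$. The maximum of $Z^{7/2}(9.8-7Z)/(1-2\xi Z)$ on $[1,1.4]$ is found from a quadratic equation. It is less than $6.73$ for $\xi=1/4$, and less than $9.47$ for $\xi=0.3$. So the bound is at least $0.28$ at both values of $\xi$, and concavity finishes the proof.
\end{proof}

\subsection{Codimension two: close neighbors}

Let $\sigma=\{1,2\}$. Then
\begin{equation}\label{ridge}
\Theta=\Big[3(z_2s_1+z_1s_2)+\dr\big(\Psi_2-21L_\sigma y^2\big)\Big]-\da\Big[42L_\sigma y^2+\tfrac14-\Psi_2\Big],
\end{equation}
where $L_\sigma y^2=y(5y-2\eta)/3$. This subsection treats $\delta_1+\delta_2\le2$. The facets pay for the radial excess, and the penalty pays for the angular excess.

\emph{The radial part.} First,
\begin{equation}\label{PsiH}
\Psi_2+\tfrac34H_+\ge0\quad\text{on }[0,1/3].
\end{equation}
This is clear for $y\le1/6$. Beyond that point $\frac34H$ is convex, and its tangents at $\frac16,\frac15,\frac14$ bound it below, on the three intervals with endpoints $\frac16,\frac15,\frac14,\frac13$, by
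$$0.15+8.5(y-\tfrac16),\qquad0.59+19(y-\tfrac15),\qquad2.5+69(y-\tfrac14).$$
Since $\Psi_2$ is concave, its values at these four points give (\ref{PsiH}).

Now $1/4\ge\xi_i\ge\delta_i/(2(u-1))$, and $z_2\delta_1+z_1\delta_2\ge\dr$. By Lemmas~\ref{facet} and~\ref{moment} and by (\ref{PsiH}), the mean of the first bracket of (\ref{ridge}) is at least
$$\dr\Big(\frac{1.68}{u-1}-\frac{21}{(u+2.25)^2}\Big).$$
The coefficient of $\dr$ is positive, because $(u+2.25)^2\ge13(u-1)$.

\emph{The angular part.} By concavity, (\ref{psi2}) and the value $\Psi_2(1/3)$,
$$\tfrac14-\Psi_2\le8.6(y-\tfrac2{15})_++11.4(y-\tfrac15)_++60(y-\tfrac14)_+.$$
Bound the second bracket of (\ref{ridge}) by this function plus $42(L_\sigma y^2)_+$. The bound is nonnegative, so $F_\sigma$ may be enlarged to the ball $|x-o|^2\le\eta$, whose volume element is $3\kappa_6(\eta-y)^2dy$. The term $42(L_\sigma y^2)_+$ integrates to $1.45152\,\kappa_6\eta^5$, and $(y-c)_+$ integrates to $\kappa_6(\eta-c)_+^4/4$.

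One has $\eta(1-\eta)^5\le0.067$. For $c\ge2/15$, the function $(1-c/\eta)_+^4(1-\eta)^5$ is nondecreasing on $(0,1/3]$. Hence the integral of the second bracket is at most $\kappa_6\eta^4/(1-\eta)^5$ times
$$1.45152\cdot0.067+\tfrac14(\tfrac23)^5(8.6\cdot0.6^4+11.4\cdot0.4^4+60\cdot0.25^4)<0.152.$$
On the other hand, $\langle R_\sigma\rangle_\sigma=\frac{\sqrt\Delta}{336u}\int_{F_\sigma}\Theta$, and (\ref{pen}) gives
$$\frac{336u}{\sqrt\Delta}\,\beta P_{12}\ge2.4\cdot0.96^2\,b\,\frac{\kappa_6\eta^4}{(1-\eta)^5}\,\da.$$
Since $2.4\cdot0.96^2\,b>0.157$, this case of Theorem~\ref{est} follows, with strict inequality if $\dr$ or $\da$ is positive.

\subsection{Codimension two: distant neighbors}

Suppose $\delta_1+\delta_2>2$, with $\alpha_1\ge\alpha_2$. No penalty is needed in this case. Since $z_i\ge1/(1-\alpha_i)$, one has $\dr\ge\delta_1+\delta_2$, and so $y\le1/5$ on $F_\sigma$. Also $z_1\ge z_2\ge1+A_{12}z_1\ge1+\da/2$. Put
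$$p(\delta)=0.659-\frac{1.604}{\delta+4.38}-\frac{16.5}{(\delta+4.38)^2}-\frac{21}{(\delta+5.25)^2}.$$
If $s_1,s_2\ge0$ and $s_1+s_2\ge c$ on $F_\sigma$, then (\ref{ridge}) and Lemmas~\ref{minor} and~\ref{moment} bound the mean $\bar\Theta$ of $\Theta$:
$$\bar\Theta\ge3c\,(1+\da/2)+\delta p(\delta)-\da\Big(\frac14+\frac{21}{(\delta+5.25)^2}\Big).$$

Suppose both indices are near. Then $\xi_1+\xi_2\ge1/4$, so Lemma~\ref{facet} allows $c=0.28$. As $\da\le\delta-2$,
\begin{equation}\label{B1}
\bar\Theta\ge0.84+\delta p(\delta)-0.23(\delta-2).
\end{equation}
Otherwise $\delta_1>3$, so $y\le1/6$ and $\da\le\delta-3$. Taking $c=0.177$ gives
\begin{equation}\label{B2}
\bar\Theta\ge0.53+\delta p(\delta)-0.3(\delta-3).
\end{equation}
For $\delta\ge3$, (\ref{B1}) implies (\ref{B2}).

The function $p$ is concave and increasing, with values at least $-0.4$, $-0.17$, $-0.013$, $0.3$ at $\delta=2,3,4,8$. Replacing $p$ by its chords gives these lower bounds on $\bar\Theta$:
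$$\begin{array}{ll}
0.04-0.17\epsilon+0.23\epsilon^2,&\delta=2+\epsilon\in[2,3],\\
0.02+0.001\epsilon+0.157\epsilon^2,&\delta=3+\epsilon\in[3,4],\\
0.178-0.001\epsilon+0.078\epsilon^2,&\delta=4+\epsilon\in[4,8].
\end{array}$$
All are positive. For $\delta\ge8$, the bound $p\ge0.3$ suffices. This proves Theorem~\ref{est}.\qed

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (\ref{ident}) and (\ref{const}),
\begin{align*}
\vol(\Omega_{trunc})-1={}&\beta\Big(240-\sum_i\omega_i-\sum_{i<j}P_{ij}\Big)+\beta\sum_{\{i,j\}\text{ not a simplex}}P_{ij}\\
&+\sum_{\sigma=\{i,j\}}\big(\langle R_\sigma\rangle_\sigma+\beta P_{ij}\big)+\sum_{|\sigma|\ge3}\langle R_\sigma\rangle_\sigma+\sum_{|\sigma|\le7}\phi_\sigma\Gamma_\sigma(0).
\end{align*}
Every term is nonnegative, by Theorems~\ref{kiss} and~\ref{est}. This proves the inequality.

Suppose that every term vanishes. As $\Gamma_i(0)>0$, each $\phi_i$ is zero, so each index lies in a simplex with two elements. All such simplices have excess zero. Hence $\alpha_i=0$, $v_i=w_i$ and $\omega_i=1$ for all $i$. A pair that is a simplex has $t=1/2$, so $P_{ij}=0$ for every pair. The first term now shows that there are $240$ indices. The zeros of $K_0$ show that $v_i\cdot v_j\in\{-2,-1,0,1\}$ for $i\ne j$. Thus the $v_i$ form a root system $E_8$.

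Conversely, suppose that the $v_i$ form this root system. They cut out the cell of the lattice they generate \cite[Ch.~21]{CS}. This cell has volume $1$ and lies in the closed unit ball, so centers at distance at least $2$ do not affect it.
\end{proof}

\end{document}
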